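\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\dsk}{\mathbb{D}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Proj}{Proj}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{\bf Completeness in K\"ahler-Einstein theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yau raised the problem of deciding which quasi-projective manifolds carry a complete K\"ahler-Einstein metric of negative scalar curvature. We prove that the K\"ahler-Einstein metric of a log canonical pair with ample log canonical divisor is complete on the klt locus, provided this locus is smooth and disjoint from the boundary. Nothing is assumed about the singularities at infinity. Conversely, these are the only examples among manifolds with finitely generated log canonical ring. This settles Yau's problem for all affine manifolds and for all quasi-projective manifolds of dimension at most four. It also shows that the almost complete metrics of Tian and Yau are complete when the log canonical divisor is semi-ample.
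\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

By the theorem of Aubin and Yau, a projective manifold has a K\"ahler-Einstein metric of negative scalar curvature exactly when its canonical bundle is ample. S.-T. Yau \cite{Yau2} proposed to extend this theory to complete metrics on open manifolds. For bounded domains the answer is pseudoconvexity \cite{CY2}, \cite{MY}. Now let $U=X\setminus D$, where $X$ is a projective manifold and $D$ is a reduced simple normal crossing divisor. A complete metric exists if $K_X+D$ is ample \cite{Kob1}, but this condition is far from necessary. When $K_X+D$ is nef, big and ample modulo $D$, Tian and Yau \cite{TY} constructed a K\"ahler-Einstein metric which they called \emph{almost complete}, and they left its completeness open. Later, Berman and Guenancia \cite{BG} attached a K\"ahler-Einstein current to every log canonical pair with ample log canonical divisor. Their construction says nothing about distances.

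This leads to two problems.
\begin{itemize}
\item Decide whether these canonical metrics are complete.
\item Characterize the quasi-projective manifolds which carry a complete K\"ahler-Einstein metric of negative scalar curvature.
\end{itemize}

Throughout, K\"ahler-Einstein means $\Ric(\omega)=-\omega$, and $\Nklt$ denotes the locus where a pair fails to be klt. Our answer to the first problem is the following.

\begin{theorem}\label{th1}
Let $(Z,B)$ be a projective log canonical pair with $K_Z+B$ ample. Assume that $U=Z\setminus\Nklt(Z,B)$ is smooth and disjoint from the support of $B$. Then $U$ carries a complete K\"ahler-Einstein metric, namely the restriction of the Berman-Guenancia current of $(Z,B)$.
\end{theorem}

For the second problem we use the log canonical ring
\[
R(U)=\bigoplus_{m\geq0}H^0\bigl(X,m(K_X+D)\bigr),
\]
which depends only on $U$. If it is finitely generated and $K_X+D$ is big, then $Z=\Proj R(U)$, together with the image $B$ of $D$, is the \emph{log canonical model} of $U$.

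\begin{theorem}\label{th2}
Let $U$ be a quasi-projective manifold such that $R(U)$ is finitely generated. This holds for instance if $U$ is affine or if $\dim U\leq4$. The following are equivalent.
\begin{enumerate}
\item $U$ has a complete K\"ahler-Einstein metric.
\item $U$ has a complete K\"ahler metric whose Ricci curvature lies between two negative constants.
\item $U$ is of log general type, and the natural map to its log canonical model $(Z,B)$ is an isomorphism of $U$ onto $Z\setminus\Nklt(Z,B)$.
\end{enumerate}
\end{theorem}

Finite generation is only needed to pass from (2) to (3), and we do not remove it there. It follows in every dimension from the existence of good minimal models. We make no use of the recent announcements on abundance, such as \cite{OAI}.

Two special cases are worth recording. The second one concerns Tian's proposal \cite{Tian} to recover complete metrics from metrics with small cone angles.

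\begin{corollary}\label{cor1}
Assume that $K_X+D$ is semi-ample. Then $X\setminus D$ has a complete K\"ahler-Einstein metric if and only if $K_X+D$ is ample modulo $D$. In this case the Tian-Yau metric is complete.
\end{corollary}

\begin{corollary}\label{cor2}
Assume that $K_X+D$ is semi-ample and that $K_X+\alpha D$ is ample for all $\alpha<1$ close to one. As $\alpha\to1$, the K\"ahler-Einstein metrics with cone angle $2\pi(1-\alpha)$ along $D$ converge to the complete K\"ahler-Einstein metric of $X\setminus D$, smoothly on compact sets and in the pointed Gromov-Hausdorff sense.
\end{corollary}

Let us compare these statements with earlier work. For surfaces, completeness is understood through the classification of log canonical singularities \cite{Kob2}, \cite{DFS}. In higher dimension it was known, to the best of our knowledge, only under additional hypotheses at infinity. Wu \cite{Wu} obtained complete metrics under further positivity assumptions along $D$. Guenancia and Wu \cite{GW} found cusp asymptotics on the locus where the pair has simple normal crossings. Song \cite{Song} and Song-Sturm-Wang \cite{SSW} proved that the non-klt locus lies at infinite distance when $Z$ is a limit of smooth canonically polarized manifolds. Their results allow klt singularities in the interior, which we do not treat. Datar-Fu-Song \cite{DFS} proved completeness near an isolated log canonical singularity which is smoothable or two-dimensional, and Dang-Vu \cite{DV} proved almost completeness of the Berman-Guenancia metric when $K_X+D$ is big and nef. In Theorem \ref{th1} the singularities need not be isolated or smoothable, and $U$ need not have any smooth compactification with $K_X+D$ nef. Corollary \ref{cor2} is due to Guenancia \cite{Gue} when $K_X+D$ is ample and to Biquard-Guenancia \cite{BiG} for ball quotients. Weak convergence is proved in general in \cite{DV}.

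The algebraic part of our argument resembles an idea of G. Di Cerbo and L. F. Di Cerbo \cite{DD}. They regard a log canonical pair $(X,D)$ as the endpoint of the family of klt pairs $(X,\alpha D)$. The cone and base point free theorems apply to these pairs, and they produce a segment of ample classes, each carrying a K\"ahler-Einstein metric. In particular, the ampleness hypothesis of Corollary \ref{cor2} is characterized numerically in \cite{DD}, and it forces ampleness for all $\alpha\in(\frac{n+1}{n+2},1)$. In general no such segment exists on a smooth compactification. We lower the boundary coefficients and run the klt minimal model program. This leads to a singular compactification $Y$ of $U$ whose boundary is a $\qq$-Cartier divisor made of log canonical places, and on $Y$ there is a segment of ample classes ending at $K_Z+B$.

The main analytic step is to show that the twisted K\"ahler-Einstein metrics in these classes are complete, although $Y$ is singular at infinity. Their Ricci curvature is bounded below, so a mean value inequality carries completeness to the endpoint of the segment. Estimates on geodesic balls of approximating metrics play a similar role in \cite{Song}, where the approximations come from a smoothing.

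Sections \ref{analysis} and \ref{geometry} collect the analytic and the algebraic tools. Section \ref{twisted} treats the twisted metrics, and Section \ref{limit} passes to the limit and proves Theorem \ref{th1}. Section \ref{converse} contains the proofs of Theorem \ref{th2} and of the corollaries.

\section{Maximum principles on open K\"ahler manifolds}\label{analysis}

We write $dd^c=\sqrt{-1}\partial\overline\partial$ and $du\wedge d^cu=\sqrt{-1}\partial u\wedge\overline\partial u$. Thus $\Ric(\omega)=-dd^c\log\omega^n$, and we put $\Delta_\omega u=\tr_\omega dd^cu$. Defining sections of divisors are measured with smooth Hermitian metrics, scaled so that their norm is at most $e^{-1}$. For a reduced divisor, the norm of the defining section is the product of the norms for its components. The letters $c$ and $C$ denote positive constants which may change from line to line.

The first tool is the Schwarz lemma for volume forms, see \cite[Section 2.4]{SKob}. Let $d\lambda$ be the Euclidean volume form.

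\begin{lemma}\label{ahlfors}
Let $u$ be a smooth strictly plurisubharmonic function on $(\dsk^*)^k\times\dsk^{n-k}$ with $(dd^cu)^n\geq e^ud\lambda$. On the set where all $|z_i|\leq\frac12$ we have
\[
e^u\leq C(n)\prod_{i\leq k}|z_i|^{-2}(\log|z_i|^2)^{-2}.
\]
\end{lemma}

The second is a local maximum principle in the style of Cheng and Yau \cite{CY1}. It requires no growth assumption.

\begin{lemma}\label{local}
Let $\omega$ be complete with $\Ric(\omega)\geq-b\omega$. If $\Delta_\omega F\geq Ge^{aF}-b$ on the ball $B(x,1)$, for constants $a,G>0$, then $Ge^{aF(x)}\leq C(n,a,b)$.
\end{lemma}

\begin{proof}
Let $r$ be the distance from $x$. The function $(1-r^2)^2e^{aF}$ attains its maximum at an interior point $y$ of the ball. By Calabi's trick we may assume that $r^2$ is smooth at $y$. The Laplacian comparison theorem gives
\[
a\Delta_\omega F\leq-2\Delta_\omega\log(1-r^2)\leq C(1-r^2)^{-2}
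\]
at $y$. Hence $G(1-r^2)^2e^{aF}\leq C$ at $y$, and therefore at $x$.
\end{proof}

\begin{corollary}\label{compare}
Let $\omega$ be complete with $\Ric(\omega)\geq-b\omega$. Let $\mu$ be a volume form, write $\omega^n=e^\varphi\mu$, and let $\theta$ be a real $(1,1)$-form with $\theta+dd^c\varphi\leq b\omega$. If $w$ is smooth, $\theta+dd^cw\geq0$ and $(\theta+dd^cw)^n\geq Ge^w\mu$ for a positive continuous function $G$, then
\[
w(x)-\varphi(x)\leq C(n,b)-\log\inf_{B(x,1)}G.
\]
\end{corollary}

\begin{proof}
The arithmetic-geometric mean inequality gives $\Delta_\omega(w-\varphi)\geq nG^{1/n}e^{(w-\varphi)/n}-nb$, and Lemma \ref{local} applies.
\end{proof}

Yau's Schwarz lemma \cite{Yau1}, \cite{MY} is the sharp form of this comparison: a complete K\"ahler-Einstein metric has the largest volume form among all K\"ahler-Einstein metrics on the same manifold. In particular it is unique.

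We also use the Chern-Lu inequality. If the bisectional curvature of a K\"ahler metric $\omega'$ is at most $K\geq0$, and $\Ric(\omega)\geq-\omega-\beta$ with $\beta\geq0$, then
\begin{equation}\label{chernlu}
\Delta_\omega\log\tr_\omega\omega'\geq-1-\tr_\omega\beta-2K\tr_\omega\omega'.
\end{equation}

The next statement follows from the mean value inequality of Li and Schoen \cite[Theorem 2.1]{LS}. One applies it on $U\times\rr$ to $u(x)\cosh(\kappa s)$, which is subharmonic for $\kappa=\kappa(n)$ large.

\begin{theorem}[Li-Schoen]\label{mean}
Let $(U,\omega)$ be complete with $\Ric(\omega)\geq-\omega$. If $u\geq0$ and $\Delta_\omega u\geq-nu$, then for all $p\in U$ and $R\geq1$
\[
\sup_{B(p,R)}u\leq\frac{C(n,R)}{\vol B(p,1)}\int_Uu\,\omega^n.
\]
\end{theorem}

Finally, we recall the basic existence theorem, see \cite{CY2}, \cite{Kob1} and \cite{TY}.

\begin{theorem}[Cheng-Yau, Kobayashi, Tian-Yau]\label{poincare}
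Let $\omega_X$ be a K\"ahler form and $dV$ a smooth volume form on a projective manifold $X$. Let $D=\sum D_i$ be a reduced simple normal crossing divisor with defining sections $\sigma_i$. There is a smooth function $\varphi$ on $X\setminus D$ such that
\[
(\omega_X+dd^c\varphi)^n=e^\varphi\,|\sigma_D|^{-2}dV,\qquad\varphi=-2\sum\log(-\log|\sigma_i|^2)+O(1),
\]
and $\omega_X+dd^c\varphi$ is a K\"ahler metric quasi-isometric to the Poincar\'e metric near $D$.
\end{theorem}

We shall take limits of solutions of such equations several times. Suppose that, on each compact set, the potentials are uniformly bounded and the metrics are uniformly bounded below. The equation then bounds the metrics from above, and the Evans-Krylov and Schauder estimates give a subsequence converging in $C^\infty_{loc}$.

\section{Models and potentials from algebraic geometry}\label{geometry}

Our terminology is that of \cite{KM} and \cite{Kol}. The first two results are both proved by lowering the boundary coefficients until the pair becomes klt. The first is well known.

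\begin{proposition}\label{fg}
The ring $R(U)$ is finitely generated if $U$ is affine or if $\dim U\leq4$.
\end{proposition}

\begin{proof}
The second case is the main theorem of \cite{Fuj1}. If $U$ is affine, we can choose $(X,D)$ so that there is an ample divisor $H=\sum h_iD_i$ with all $h_i>0$. Take a small rational $\epsilon>0$ and a general effective $\qq$-divisor $H'\sim_\qq H$ with small coefficients. The boundary $(D-\epsilon H)+\epsilon H'$ is klt and $\qq$-linearly equivalent to $D$. Now apply \cite[Corollary 1.1.2]{BCHM}.
\end{proof}

The second is a refinement of the dlt modification. A statement of this kind appears in Fujino's work \cite{Fuj2}, and we include the argument.

\begin{proposition}\label{dlt}
Let $(Z,B)$ and $U$ be as in Theorem \ref{th1}. There are a $\qq$-factorial dlt pair $(Y,\Gamma)$ with $\Gamma$ reduced and a projective birational morphism $f:Y\to Z$ such that $K_Y+\Gamma=f^*(K_Z+B)$ and $f$ maps $Y\setminus\Gamma$ isomorphically onto $U$.
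\end{proposition}

\begin{proof}
The components of $B$ lie in $\Nklt(Z,B)$, so $B$ is reduced. Let $(Y_1,\Gamma_1)$ be a $\qq$-factorial dlt modification \cite[Section 1.4]{Kol}. It is crepant and extracts only log canonical places. Over the smooth variety $U$ it is small, hence an isomorphism.

Fix a rational $\alpha\in(0,1)$. The pair $(Y_1,\alpha\Gamma_1)$ is klt, and $K_{Y_1}+\alpha\Gamma_1$ is numerically equivalent to $-(1-\alpha)\Gamma_1$ over $Z$. By \cite{BCHM} it has a $\qq$-factorial minimal model $(Y_2,\alpha\Gamma_2)$ over $Z$, and nothing changes over $U$. The pair $(Y_2,\Gamma_2)$ is crepant to $(Z,B)$ and its non-klt locus is $\Gamma_2$. Thus $\Gamma_2$ maps onto $Z\setminus U$. Since $-\Gamma_2$ is nef over $Z$, every fiber meeting $\Gamma_2$ is contained in it \cite[Lemma 3.39]{KM}. Therefore $Y_2\setminus\Gamma_2=U$.

Let $(Y,\Gamma)$ be a $\qq$-factorial dlt modification of $(Y_2,\Gamma_2)$. As $\Gamma_2$ is $\qq$-Cartier, its preimage $Y\setminus U$ is a divisor. Each of its components is exceptional or is a strict transform of a component of $\Gamma_2$. Hence $Y\setminus U=\Gamma$.
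\end{proof}

We next construct two auxiliary potentials. The second is modeled on the usual potential $|s|^{2\gamma}$ of a cone metric.

\begin{lemma}\label{potentials}
Let $\pi:X\to W$ be a birational morphism from a projective manifold to a normal projective variety. Let $\theta$ be a smooth closed form on $X$ which dominates a positive multiple of the pull-back of a Fubini-Study form on $W$. Let $F=\sum_{i=1}^rF_i$ be a simple normal crossing divisor containing the exceptional locus, with defining sections $s_i$. Fix a K\"ahler form $\omega_X$ and put
\[
\omega_F=\omega_X+\sum d\log|s_i|^2\wedge d^c\log|s_i|^2.
\]
\begin{enumerate}
\item There is a smooth function $\rho$ on $X\setminus F$ with $\theta+dd^c\rho\geq c\,\omega_X$ and $C\log|s_F|^2\leq\rho\leq c\log|s_F|^2$.
\item For every $\gamma>0$ there is a bounded smooth function $v$ on $X\setminus F$ with $\theta+dd^cv\geq c|s_F|^{2\gamma}\omega_F$.
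\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the hyperplane class of $W$ and let $A$ be ample on $X$. By Nakamaye's theorem \cite[Theorem 10.3.5]{Laz}, the stable base locus of $m\pi^*H-A$ is contained in $F$ for large $m$. Take sections $g_j$ of a multiple of this divisor without common zeros outside $F$. A suitable positive multiple of $\log\sum|g_j|^2$, minus a constant, satisfies the first inequality and is non-positive. It is at least $C\log|s_F|^2$ by the Nullstellensatz. Adding a small multiple of $\log|s_F|^2$ gives (1).

Put $\rho_0=\rho$ and $\rho_i=\rho+\eta\log|s_i|^2$, with $\eta>0$ so small that $\theta+dd^c\rho_i\geq c\,\omega_X$ for all $i$. Choose $\kappa>0$ with $|s_F|^{2\gamma}\leq e^{\kappa\rho_i}\leq1$ for all $i$. Since $\theta\geq0$,
\[
\theta+\kappa^{-1}dd^ce^{\kappa\rho_i}\geq e^{\kappa\rho_i}\bigl(\theta+dd^c\rho_i+\kappa\,d\rho_i\wedge d^c\rho_i\bigr)\geq c|s_F|^{2\gamma}\bigl(\omega_X+d\rho_i\wedge d^c\rho_i\bigr).
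\]
Let $v$ be the average of the functions $\kappa^{-1}e^{\kappa\rho_i}$, $0\leq i\leq r$. As $\eta\,d\log|s_i|^2=d\rho_i-d\rho_0$, we obtain (2).
\end{proof}

In local coordinates $\omega_F$ is comparable to the Euclidean metric with $dz_i$ replaced by $dz_i/z_i$ for each branch of $F$. In particular $\omega_F^n\geq c|s_F|^{-2}dV$.

The following notation is used in the rest of the paper. Let $(Z,B)$ be a projective log canonical pair with $K_Z+B$ ample, and let $U\subset Z$ be a smooth dense open subset disjoint from $B$. A Fubini-Study metric on $K_Z+B$ has curvature form $\theta_0$. It determines a smooth volume form $\mu$ on $U$ with $dd^c\log\mu=\theta_0$. A solution of
\begin{equation}\label{KE}
(\theta_0+dd^c\varphi)^n=e^\varphi\mu,\qquad\theta_0+dd^c\varphi>0,
\end{equation}
is the same thing as a K\"ahler-Einstein metric on $U$. Let $X\to Z$ be a log resolution which is an isomorphism over $U$ and such that $F=X\setminus U$ is a simple normal crossing divisor. If $a_i\geq0$ is the log discrepancy of $F_i$, then
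\begin{equation}\label{mu}
\mu=\prod|s_i|^{2(a_i-1)}\,dV
\end{equation}
for a smooth volume form $dV$ on $X$. The locus $\Nklt(Z,B)$ is the image of the $F_i$ with $a_i=0$. We denote forms and their pull-backs by the same letter.

\begin{lemma}\label{sub}
Let $\psi$ be a smooth function on $U$ with $\theta_0+dd^c\psi\geq0$ and $\psi\leq\kappa\sum_{a_i=0}\log|s_i|^2+C$ for some $\kappa>0$. There are $\beta>0$ and a smooth function $w$ on $U$ such that $w-\psi/2$ is bounded and
\[
\theta_0+dd^cw\geq\tfrac12(\theta_0+dd^c\psi),\qquad(\theta_0+dd^cw)^n\geq c|s_F|^{-\beta}e^w\mu.
\]
\end{lemma}

\begin{proof}
Let $\beta$ be the minimum of $\kappa/2$ and of the non-zero $a_i$. By \eqref{mu} we have $e^{\psi/2}\mu\leq C|s_F|^{2\beta-2}dV$. Take $v$ from Lemma \ref{potentials} with $\gamma=\beta/(2n)$ and put $w=(\psi+v)/2$. Then $(\theta_0+dd^cw)^n\geq c|s_F|^{\beta-2}dV$.
\end{proof}

\section{Completeness for ample classes on a dlt model}\label{twisted}

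Let $(Z,B)$ and $U$ be as in Theorem \ref{th1}, with $U\neq Z$, and let $(Y,\Gamma)$ be given by Proposition \ref{dlt}. Fix a Fubini-Study form $\omega_Y$ on $Y$. For $\epsilon\in(0,1]$ the form $\theta_\epsilon=\theta_0+\epsilon\omega_Y$ is K\"ahler on $Y$. If $(Y,\Gamma)$ were log smooth, Theorem \ref{poincare} would answer the following question.

\begin{question}\label{q1}
Is there a complete metric $\theta_\epsilon+dd^c\varphi$ on $U$ with volume form $e^\varphi\mu$?
\end{question}

In this section $\epsilon$ is fixed, constants may depend on it, and we write $\theta=\theta_\epsilon$. Let $\pi:X\to Y$ be a log resolution which is an isomorphism over the simple normal crossing locus of $(Y,\Gamma)$. Let $D=\sum D_i$ be the strict transform of $\Gamma=\sum\Gamma_i$ and let $E=\sum E_j$ be the exceptional locus, which is a divisor because $Y$ is $\qq$-factorial. Denote their defining sections by $\sigma_i$ and $e_j$, and write $|e|=\prod|e_j|$. Then $U=X\setminus(D+E)$. Since the pair is dlt,
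\[
\mu=\prod|e_j|^{2(a_j-1)}\,|\sigma_D|^{-2}dV\qquad\text{with all }a_j>0.
\]
Put $\tau_i=-\log|\sigma_i|^2$ and $\tau_E=1-\log|e|^2$.

On $Y$, let $s_i$ be a defining section of a Cartier multiple of $\Gamma_i$. For a large constant $M$ define
\[
t_i=M-\log|s_i|^2,\qquad\chi=-2\sum\log t_i,\qquad\hat\omega=\theta+dd^c\chi.
\]
The pull-back of $s_i$ vanishes on $D_i$ and on some of the $E_j$. Hence
\begin{equation}\label{ti}
c\,\tau_i\leq t_i\leq C\tau_i\tau_E.
\end{equation}
The forms $dd^ct_i$ extend smoothly to $Y$, so for $M$ large
\begin{equation}\label{model}
\tfrac12\theta+2\sum\frac{dt_i\wedge d^ct_i}{t_i^2}\leq\hat\omega\leq2\theta+2\sum\frac{dt_i\wedge d^ct_i}{t_i^2}.
\end{equation}

\begin{lemma}\label{target}
The metric $\hat\omega$ is complete on $U$, and its bisectional curvature is bounded above.
\end{lemma}

\begin{proof}
The function $-\chi$ is proper and has bounded gradient by \eqref{model}. This gives completeness.

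Let $y$ be a point lying on exactly the components $\Gamma_1,\dots,\Gamma_k$. Embed a neighborhood of $y$ in $\cc^N$ and extend $s_1,\dots,s_k$ to holomorphic functions. For $M$ large, the form $\theta-2\sum_{i>k}dd^c\log t_i$ extends to a K\"ahler form there. Now embed the neighborhood in $\cc^N\times\cc^k$ as the graph $x_i=s_i$, and add $dd^c\sum|x_i-s_i|^2$, which vanishes on the graph. This exhibits $\hat\omega$ as the restriction of a Carlson-Griffiths metric on the complement of $\{x_1\cdots x_k=0\}$. Such a metric has bounded curvature \cite{Kob1}, and bisectional curvature decreases on complex submanifolds. We conclude by the compactness of $Y$.
\end{proof}

The answer to Question \ref{q1} is positive.

\begin{theorem}\label{main}
There is a smooth function $\varphi$ on $U$ such that $\omega=\theta+dd^c\varphi$ satisfies
\[
\omega^n=e^\varphi\mu,\qquad|\varphi-\chi|\leq C,\qquad\omega\geq c\,\hat\omega,\qquad\int_U\omega^n=\int_X\theta^n.
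\]
In particular $\omega$ is complete and $\Ric(\omega)=-\omega+\epsilon\omega_Y\geq-\omega$.
\end{theorem}

On the simple normal crossing locus, estimates of this type are proved in \cite{GW}. What we need is that they hold up to the singular points of $Y$. We first allow errors along $E$, and we then remove them.

\begin{lemma}\label{rough}
There is a K\"ahler metric $\omega=\theta+dd^c\varphi$ on $U$ with $\omega^n=e^\varphi\mu$ and
\[
\chi-C\leq\varphi\leq\chi+C\tau_E,\qquad\log\tr_\omega\hat\omega\leq C\tau_E.
\]
\end{lemma}

\begin{proof}
For $\delta\in(0,1]$ put $\mu_\delta=\prod(|e_j|^2+\delta)^{a_j-1}|\sigma_D|^{-2}dV$. Theorem \ref{poincare} gives metrics $\omega_\delta=\theta+\delta\omega_X+dd^c\varphi_\delta$ of Poincar\'e type on $X\setminus D$ with
\[
\omega_\delta^n=e^{\varphi_\delta}\mu_\delta,\qquad\varphi_\delta=-2\sum\log\tau_i+O_\delta(1).
\]
It suffices to prove the three estimates for $\varphi_\delta$ and $\omega_\delta$, with constants independent of $\delta$. A subsequence then converges smoothly on $U$. Let $\rho$ and $v$ be given by Lemma \ref{potentials} for $\pi$, $\theta$ and the divisor $E$. Here we take $\gamma=a/n$, where $a$ is the minimum of $1$ and the $a_j$.

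\emph{The lower bound.} By \eqref{model}, the function $w=\chi+v/2$ satisfies
\[
\theta+dd^cw\geq c|e|^{2\gamma}\Bigl(\omega_E+\sum t_i^{-2}dt_i\wedge d^ct_i\Bigr).
\]
Where $D_i=\{z_i=0\}$, the form $\partial t_i$ is a non-zero multiple of $dz_i/z_i$ plus a form bounded with respect to $\omega_E$. As all $t_i\geq1$, it follows that
\[
(\theta+dd^cw)^n\geq c|e|^{2a-2}e^\chi|\sigma_D|^{-2}dV\geq c\,e^w\mu_\delta.
\]
After subtracting a constant from $w$, we may assume $(\theta+dd^cw)^n\geq e^w\mu_\delta$ for all $\delta$.

By \eqref{ti}, $w-\varphi_\delta$ is bounded above. So for $\eta>0$ the function $w-\varphi_\delta+\eta\log(|\sigma_D|^2|e|^2)$ attains its maximum on $U$. If $\eta$ is small compared with $\delta$, then $\omega_\delta\geq\theta+dd^cw$ at the maximum point, and so $w\leq\varphi_\delta$ there. Letting $\eta\to0$ gives $\varphi_\delta\geq w\geq\chi-C$.

\emph{The upper bound.} Work on a coordinate polydisc in $X$ where $D=\{z_1\cdots z_l=0\}$ and $E=\{z_{l+1}\cdots z_k=0\}$. Write $\theta+\delta\omega_X=dd^cp_\delta$ with $p_\delta$ uniformly bounded. For $b=\max a_j$ we have $\mu_\delta\geq c\,h\,d\lambda$, where $h=|z_{l+1}\cdots z_k|^{2b}|z_1\cdots z_l|^{-2}$. The function $\log h$ is pluriharmonic on $U$, so Lemma \ref{ahlfors} applies to $\varphi_\delta+p_\delta+\log h-C$. It gives $\varphi_\delta\leq-2\sum\log\tau_i+C\tau_E$. By \eqref{ti}, $\varphi_\delta\leq\chi+C\tau_E$.

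\emph{The trace.} Put $\psi_\delta=\sum_{a_j>1}(a_j-1)\log(|e_j|^2+\delta)$. Since $dd^c\log(|e_j|^2+\delta)\geq-C\omega_X$, we have $\Ric(\omega_\delta)\geq-\omega_\delta-\beta$ on $U$, with $\beta=C\omega_X+dd^c\psi_\delta\geq0$. Taking traces and Laplacians with respect to $\omega_\delta$, we get from \eqref{chernlu} and Lemma \ref{target}
\[
\Delta(\log\tr\hat\omega+\psi_\delta)\geq-1-C\tr\omega_X-C\tr\hat\omega.
\]
Moreover $\Delta\rho\geq c\tr\omega_X-2\tr\hat\omega$ and $\Delta(\chi-\varphi_\delta)\geq\tr\hat\omega-n$. Choose $A$ large, then $A'$ large, and let $\eta\in(0,1]$. The function
\[
Q=\log\tr\hat\omega+\psi_\delta+A\rho+A'(\chi-\varphi_\delta)+\eta\log|\sigma_D|^2
\]
satisfies $\Delta Q\geq\tr\hat\omega-C$.

By \eqref{ti} and \eqref{model}, $\hat\omega\leq C_\delta|e|^{-2}\omega_\delta$. Since $\rho\leq c\log|e|^2$ and $A$ is large, $Q$ tends to $-\infty$ along $D+E$. At its maximum point $\tr\hat\omega\leq C$, and the other terms of $Q$ are uniformly bounded above. Thus $Q\leq C$ on $U$. Let $\eta\to0$. As $\psi_\delta$, $\rho$ and $\chi-\varphi_\delta$ are all at least $-C\tau_E$, we obtain $\log\tr\hat\omega\leq C\tau_E$.
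\end{proof}

The error in the potential is removed by the maximum principle on curves parallel to the strata of $\Gamma$.

\begin{lemma}\label{sharp}
We have $\varphi\leq\chi+C$ on $U$.
\end{lemma}

\begin{proof}
Let $\Sigma=\pi(E)\subset\Gamma$. By Lemma \ref{rough}, the bound holds on compact subsets of $Y\setminus\Sigma$. It remains to prove it near a point $y\in\Sigma$.

Let $\Gamma_1,\dots,\Gamma_k$ be the components through $y$ and let $W$ be their intersection. As $(Y,\Gamma)$ is dlt, $W$ has pure dimension $n-k$ and none of its components lies in $\Sigma$ \cite[Theorem 4.16]{Kol}. Thus $0\leq\dim_y(W\cap\Sigma)\leq n-k-1$. Choose holomorphic functions $g_1,\dots,g_{n-k-1}$ vanishing at $y$, such that $y$ is isolated among their common zeros on $W\cap\Sigma$. Consider the map
\[
H=(s_1,\dots,s_k,g_1,\dots,g_{n-k-1}):\overline\Omega\longrightarrow\cc^{n-1},
\]
where $\Omega$ is the intersection of $Y$ with a small ball around $y$ in a local embedding. For $\Omega$ small, $\overline\Omega$ meets no other component of $\Gamma$, and $H^{-1}(0)\cap\partial\Omega$ is disjoint from $\Sigma$. Hence the fibers of $H$ over points close to $0$ meet $\partial\Omega$ inside a fixed compact subset of $Y\setminus\Sigma$.

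Let $y'\in U$ be close to $y$. The fiber $S$ of $H$ through $y'$ lies in $U$ and has positive dimension at every point of $S\cap\Omega$. On $S$ we have $t_i=t_i(y')+O(1)$ for all $i$, and so $\chi=\chi(y')+O(1)$. Write $\theta=dd^cp$ near $\overline\Omega$ with $p$ bounded. The maximum principle for the plurisubharmonic function $\varphi+p$ on $S$ gives
\[
\varphi(y')\leq\max_{S\cap\partial\Omega}\varphi+C\leq\chi(y')+C.\qedhere
\]
\end{proof}

The error in the trace is removed by a Liouville theorem. It holds because $E$ is contracted in $Y$. Integral arguments are used for a related purpose on klt spaces in \cite{CCHSTT}.

\begin{lemma}\label{liouville}
We have $\int_U\omega^n=\int_X\theta^n$. Moreover, if $u$ is smooth on $U$, $0\leq u\leq C\tau_E$ and $\Delta_\omega u\geq0$, then $\Delta_\omega u=0$.
\end{lemma}

\begin{proof}
For $\delta\in(0,1]$, the function $t=\tau_E+\delta\sum\tau_i$ is an exhaustion of $U$. The form $\Theta=dd^ct$ extends smoothly to $X$ and represents $2\pi(E+\delta D)$. Fix a smooth non-increasing function $\eta$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$, and put $\eta_T=\eta(t/T)$. Let $R$ be a smooth closed positive $(n-1,n-1)$-form on $U$ with $\int_U\omega_X\wedge R<\infty$. We claim that
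\begin{equation}\label{flux}
\limsup_{T\to\infty}\;T\int_U|dd^c\eta_T\wedge R|\leq C_0\int_U\Theta\wedge R,
\end{equation}
where $C_0$ depends only on $\eta$.

Choose a smooth convex function $g$ with $g'(0)=-1$, $g''\geq\frac14$ on $[1,2]$ and $g=0$ on $[3,\infty)$. The function $Tg(t/T)$ has compact support, so Stokes' theorem gives
\[
\frac1T\int_Ug''(t/T)\,dt\wedge d^ct\wedge R=-\int_Ug'(t/T)\,\Theta\wedge R.
\]
The right hand side tends to $\int_U\Theta\wedge R$. On the other hand,
\[
T\,dd^c\eta_T=T^{-1}\eta''(t/T)\,dt\wedge d^ct+\eta'(t/T)\,\Theta.
\]
Both terms are supported in $\{T\leq t\leq2T\}$, and the mass of $\omega_X\wedge R$ on this set tends to zero. This proves \eqref{flux}.

Next we show by induction on $k$ that, for smooth closed real $(1,1)$-forms $\alpha_i$ on $X$,
\begin{equation}\label{mass}
\int_U\omega^k\wedge\alpha_1\wedge\dots\wedge\alpha_{n-k}=\int_X\theta^k\wedge\alpha_1\wedge\dots\wedge\alpha_{n-k}.
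\end{equation}
By linearity we may take the $\alpha_i$ to be K\"ahler. Assume \eqref{mass} for some $k<n$ and let $R=\omega^k\wedge\alpha_1\wedge\dots\wedge\alpha_{n-k-1}$. Then \eqref{flux} applies to $R$, and we use it with $\delta=1$. Since $|\varphi|\leq|\chi|+C\leq C(1+\log t)$,
\[
\int_U\eta_T(\omega-\theta)\wedge R=\int_U\varphi\,dd^c\eta_T\wedge R=O\Bigl(\frac{\log T}{T}\Bigr).
\]
By monotone convergence $\int_U\omega\wedge R=\int_U\theta\wedge R$, which gives \eqref{mass} for $k+1$. The case $k=n$ is the first assertion of the lemma.

Finally take $R=\omega^{n-1}$ and any $\delta$. We have $u\leq Ct$ with $C$ independent of $\delta$. Hence \eqref{flux} and \eqref{mass} yield
\[
0\leq\int_Udd^cu\wedge R=\lim_{T\to\infty}\int_Uu\,dd^c\eta_T\wedge R\leq C\int_X\Theta\wedge\theta^{n-1}=2\pi C\delta\int_D\theta^{n-1}.
\]
In the last equality we used that $\theta$ comes from $Y$ and that $\dim\pi(E)\leq n-2$. Now let $\delta\to0$.
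\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only the inequality $\omega\geq c\,\hat\omega$ remains to be proved. Since $\Ric(\omega)\geq-\omega$, inequality \eqref{chernlu} shows that for $A$ large the function
\[
Q=\log\tr_\omega\hat\omega+A(\chi-\varphi)
\]
satisfies $\Delta_\omega Q\geq\tr_\omega\hat\omega-C$. As $\chi-\varphi$ is bounded, there is a constant $q$ such that $\Delta_\omega Q>0$ wherever $Q>q$. Also $Q\leq C\tau_E$ by Lemma \ref{rough}.

Let $h$ be a smooth convex function which vanishes on $(-\infty,q]$ and satisfies $0<h'\leq1$ on $(q,\infty)$. Then $u=h(Q)$ fulfills the hypotheses of Lemma \ref{liouville}, and $\Delta_\omega u>0$ on $\{Q>q\}$. This set is therefore empty, and $\tr_\omega\hat\omega$ is bounded.
\end{proof}

\section{Completeness for the log canonical class}\label{limit}

The constants in Theorem \ref{main} depend on $\epsilon$, and the inequality $\omega\geq c\,\hat\omega$ fails in the limit when $f$ contracts a component of $\Gamma$. From that inequality we retain only the fact that each of the approximating metrics is complete.

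\begin{proof}[Proof of Theorem \ref{th1}]
If $U=Z$, this is the theorem of Aubin and Yau. Otherwise let $\omega_\epsilon=\theta_\epsilon+dd^c\varphi_\epsilon$ be the metrics of Theorem \ref{main}, and let $\chi\leq0$ be the model potential for $\epsilon=1$. From now on, constants do not depend on $\epsilon$.

\emph{Convergence.} We have $\theta_1+dd^c\varphi_\epsilon\geq\omega_\epsilon$. Corollary \ref{compare}, applied to $\omega_1$, gives
\begin{equation}\label{upper}
\varphi_\epsilon\leq\varphi_1+C\leq\chi+C.
\end{equation}
Apply Lemma \ref{potentials} to $X\to Z$, $\theta_0$ and $F=D+E$, and then Lemma \ref{sub} with $\psi=\rho$. We obtain a smooth function $w$ on $U$ with
\begin{equation}\label{w}
\theta_0+dd^cw\geq c\,\omega_X,\qquad(\theta_0+dd^cw)^n\geq c\,e^w\mu,\qquad w\leq c\log|s_F|^2+C.
\end{equation}
Corollary \ref{compare}, applied to $\omega_\epsilon$, gives $w\leq\varphi_\epsilon+C$. By \eqref{chernlu}, for $A$ large the function $Q=\log\tr_{\omega_\epsilon}\omega_X+A(w-\varphi_\epsilon)$ satisfies
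\[
\Delta_{\omega_\epsilon}Q\geq\tr_{\omega_\epsilon}\omega_X-C\geq c\,e^Q-C.
\]
Hence $Q\leq C$ by Lemma \ref{local}. So on compact subsets of $U$ the potentials are uniformly bounded and the metrics are uniformly bounded below. Along a sequence $\epsilon\to0$ they converge smoothly to a solution $\omega=\theta_0+dd^c\varphi$ of \eqref{KE}.

\emph{An integral bound.} By \eqref{upper} we can fix $C_1$ such that
\[
u_\epsilon:=C_1-\varphi_\epsilon\geq1-\chi\geq1.
\]
The function $xe^{-x}$ decreases on $[1,\infty)$. Using \eqref{ti}, we get
\begin{equation}\label{L1}
\int_Uu_\epsilon\,\omega_\epsilon^n=e^{C_1}\int_Uu_\epsilon e^{-u_\epsilon}\mu\leq C\int_U(1-\chi)e^\chi\mu\leq C\int_U\prod\tau_i^{-3/2}\,\mu.
\end{equation}
The last integral is finite because all $a_j>0$.

\emph{Completeness.} Since $\theta_\epsilon\geq0$,
\[
\Delta_{\omega_\epsilon}u_\epsilon=\tr_{\omega_\epsilon}\theta_\epsilon-n\geq-nu_\epsilon.
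\]
Fix $p\in U$ and $R\geq1$. By smooth convergence near $p$, the volumes of the balls $B_{\omega_\epsilon}(p,1)$ are bounded below. The metrics $\omega_\epsilon$ are complete with $\Ric(\omega_\epsilon)\geq-\omega_\epsilon$, so Theorem \ref{mean} and \eqref{L1} give
\[
1-\chi\leq u_\epsilon\leq C(R)\qquad\text{on }B_{\omega_\epsilon}(p,R).
\]
A path from $p$ of $\omega$-length less than $R$ has $\omega_\epsilon$-length less than $R$ for small $\epsilon$. Therefore $B_\omega(p,R)$ lies in the set $\{1-\chi\leq C(R)\}$, which is compact in $U$. Thus $\omega$ is complete.

Finally, \eqref{upper} and dominated convergence give
\begin{equation}\label{volume}
\int_Ue^\varphi\mu=\lim_{\epsilon\to0}\int_X\theta_\epsilon^n=\int_X\theta_0^n.
\end{equation}
So $\varphi$, which is bounded above, extends to a $\theta_0$-plurisubharmonic solution of \eqref{KE} with full Monge-Amp\`ere mass. Such a solution is unique, and it is the one constructed in \cite{BG}.
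\end{proof}

\section{Obstructions and applications}\label{converse}

It remains to see that no other manifolds occur. The essential point is the following.

\begin{question}
Can a complete metric with negatively pinched Ricci curvature put a klt point of the log canonical model at infinite distance?
\end{question}

The answer is no, since near such a point Lemma \ref{sub} provides a subsolution which is too large.

\begin{proof}[Proof of Theorem \ref{th2}]
The cases of finite generation are covered by Proposition \ref{fg}. Clearly (1) implies (2). The boundary $B$ of the log canonical model is reduced, so it lies in $\Nklt(Z,B)$. Hence (3) implies (1) by Theorem \ref{th1}.

Assume (2). After scaling, $\omega$ is complete and $-b\omega\leq\Ric(\omega)\leq-\omega$. In coordinates where $D=\{z_1\cdots z_k=0\}$, Lemma \ref{ahlfors} applies to $\log(\omega^n/d\lambda)$ and gives
\begin{equation}\label{vol}
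\omega^n\leq C|z_1\cdots z_k|^{-2}d\lambda.
\end{equation}

\emph{The manifold $U$ embeds in its log canonical model.} The metric induced by $\omega$ on $(m-1)K_U$ has curvature at least $(m-1)\omega$. Fix two points of $U$, and a compactly supported weight which equals $(n+1)\log|z|^2$ in coordinates centered at each of them and is smooth elsewhere. For all large $m$, the $L^2$-estimates on the complete manifold $U$ \cite{Dem} produce square integrable sections of $mK_U$ with prescribed $1$-jets at these points. Write such a section near $D$ as
\[
g\,(z_1\cdots z_k)^{-m}(dz_1\wedge\dots\wedge dz_n)^m.
\]
By \eqref{vol}, $g$ is square integrable, and so it extends holomorphically. Thus the section belongs to $R(U)$.

It follows that $K_X+D$ is big. As $R(U)$ is finitely generated, the map from $U$ to $Z=\Proj R(U)$ is an injective morphism. It is birational and $Z$ is normal, so it is an open embedding. After blowing up inside $D$, we may assume that it extends to a morphism $X\to Z$. We are now in the setting of \eqref{KE} and \eqref{mu}, with $F=D$. In particular $\Nklt(Z,B)\subset Z\setminus U$.

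\emph{The potential is bounded above.} Write $\omega^n=e^\varphi\mu$, so that
\[
0\leq\theta_0+dd^c\varphi=-\Ric(\omega)\leq b\omega.
\]
The components of $D$ which are not exceptional over $Z$ have $a_i=0$. By \eqref{mu} and \eqref{vol}, $\varphi$ is locally bounded above on the open set of $Z$ over which $X\to Z$ is an isomorphism. Hence it extends to a $\theta_0$-plurisubharmonic function there. The complement has codimension at least two in the normal variety $Z$. So $\varphi$ extends to all of $Z$ \cite{GR}, and $\varphi\leq C$.

\emph{There are no klt points at infinity.} Suppose that $z\in Z\setminus U$ does not lie in $\Nklt(Z,B)$. For $m$ large and divisible, choose sections $g_j$ of $m(K_Z+B)$ whose common zero set is $\Nklt(Z,B)$. The function $\psi=\frac1m\log\sum|g_j|^2$ satisfies the hypotheses of Lemma \ref{sub} and is bounded near $z$. Let $w$ be the function given by that lemma, and put $G=c|s_F|^{-\beta}$.

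Take points $x_j\in U$ converging to $z$. Then $w(x_j)-\varphi(x_j)$ is bounded below. Since $\omega$ is complete, the balls $B(x_j,1)$ leave every compact subset of $U$. Hence the infimum of $G$ on $B(x_j,1)$ tends to infinity. By Corollary \ref{compare}, $w(x_j)-\varphi(x_j)\to-\infty$. This contradiction proves (3).
\end{proof}

\begin{example}
Let $U$ be the smooth locus of a singular projective variety $Z$ with canonical singularities and ample canonical divisor. Then $U$ has a K\"ahler-Einstein metric \cite{BG}. Its log canonical model is $(Z,0)$, which is klt. So $U$ has no complete K\"ahler metric with negatively pinched Ricci curvature. If instead $Z$ is log canonical and all of its singular points are non-klt, then $U$ has a complete K\"ahler-Einstein metric, whether or not the singularities can be smoothed.
\end{example}

We finish with the two corollaries stated in Section \ref{intro}.

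\begin{proof}[Proof of Corollary \ref{cor1}]
Since $K_X+D$ is semi-ample, $R(U)$ is finitely generated. If $U$ has a complete K\"ahler-Einstein metric, it embeds in $Z$ by Theorem \ref{th2}, which means that $K_X+D$ is ample modulo $D$.

Conversely, suppose that $K_X+D$ is ample modulo $D$. Then $X\to Z$ is a crepant morphism which embeds $U$, and every component of $D$ has log discrepancy zero. So $Z\setminus U$, which is the image of $D$, equals $\Nklt(Z,B)$. Theorem \ref{th1} gives a complete metric. A complete metric is almost complete, and the almost complete K\"ahler-Einstein metric is unique \cite{TY}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The divisor $K_X+D=(K_X+\alpha D)+(1-\alpha)D$ is ample modulo $D$. Let $\omega=\theta_0+dd^c\varphi$ be the complete metric of Corollary \ref{cor1}. The cone metrics $\omega_\alpha$ exist, have bounded local potentials, and are quasi-isometric to the model cone metric \cite{JMR}, \cite{GP}. Write $\omega_\alpha^n=e^{\varphi_\alpha}\mu$ on $U$. Then $\varphi_\alpha$ solves \eqref{KE}, and
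\[
\varphi_\alpha=(1-\alpha)\log|s_D|^2+O_\alpha(1),\qquad\omega_\alpha\geq c_\alpha\omega_X.
\]
Yau's Schwarz lemma gives $\varphi_\alpha\leq\varphi$.

Construct $w$ as in \eqref{w}, with $F=D$. For $\alpha$ close to one, $w-\varphi_\alpha$ tends to $-\infty$ along $D$. Evaluating the equation at its maximum gives $w\leq\varphi_\alpha+C$, with $C$ independent of $\alpha$. The function $\log\tr_{\omega_\alpha}\omega_X+A(w-\varphi_\alpha)$ also tends to $-\infty$ along $D$. For $A$ large, \eqref{chernlu} at its maximum shows that it is uniformly bounded above. So every sequence $\alpha\to1$ has a subsequence along which $\varphi_\alpha$ converges in $C^\infty_{loc}(U)$ to some $\varphi'\leq\varphi$.

By dominated convergence and \eqref{volume},
\[
\int_Ue^{\varphi'}\mu=\lim_{\alpha\to1}(2\pi)^n(K_X+\alpha D)^n=\int_Ue^\varphi\mu.
\]
Hence $\varphi'=\varphi$, and $\omega_\alpha\to\omega$ smoothly on compact sets. Since $\omega$ is complete, its closed balls are compact in $U$. Smooth convergence on these balls gives pointed Gromov-Hausdorff convergence.
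\end{proof}

\end{document}
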